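\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\numberwithin{equation}{section}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\md}{mod}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\cov}{cov}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\ep}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}

\title[The full subcritical phase]{Scaling limit of a Brownian particle in a planar log-correlated potential: the full subcritical phase}
\author{Claude}
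\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a planar Brownian particle driven by the gradient of a log-correlated Gaussian potential of strength~$\gamma$. Armstrong, Bou-Rabee and Kuusi constructed its scaling limit for small~$\gamma$. We prove that the limit exists for every~$\gamma<2$, that this range is optimal for their time scale, and that its exit-time exponent is exactly~$2+\gamma^2/2$. The rescaled energies converge almost surely for every~$\gamma>0$. The proof is nonperturbative: tightness comes from hypercontractivity, and uniqueness from a blow-up argument and a zero--one law.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Diffusion in a planar log-correlated potential}

This paper concerns the large-scale behavior of the solution of
\begin{equation}\label{e.sde}
dX_t=\nabla\log\mathbf a(X_t)\,dt+\sqrt2\,dW_t
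\end{equation}
in~$\R^2$, where~$\log\mathbf a$ is a smooth Gaussian field whose increment over a large distance~$r$ has variance about~$2\gamma^2\log r$. The physical prediction~\cite{BCGLD,CL} is that traveling a distance~$r$ takes time~$r^{2+\gamma^2/2}$, up to a freezing transition at~$\gamma=2$. Biskup~\cite[Problem~16.13]{Bis} asked whether a diffusion of this kind has a scaling limit.

Armstrong, Bou-Rabee and Kuusi~\cite[Theorem~A]{ABK} constructed the limit, in every dimension~$d\geq2$, when the disorder is below a small unspecified threshold. We remove the smallness assumption for Gaussian potentials in the plane: their theorem holds if and only if~$\gamma<2$. We also replace their one-sided bounds on exit times and H\"older exponents by two-sided ones.

\subsection{The model}

Let~$g$ be a centered stationary Gaussian field on~$\R^2$ with realizations in~$C^{1,1}_{\rm loc}$. We assume that its covariance~$\mathsf c$ is invariant under signed permutations of the coordinates and vanishes at Euclidean distances larger than~$\sqrt2$. Define the \textbf{disorder strength}~$\gamma>0$, and two related constants, by
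\[
\mathsf c(0)=\gamma^2\log3,\qquad \tau^2:=\tfrac12\gamma^2\log 3,\qquad \beta:=2+\tfrac12\gamma^2 .
\]
By Fernique's theorem, the local norms of~$g$ have Gaussian tails. These are thus the planar Gaussian fields satisfying (g1)--(g4) of~\cite{ABK}, with no restriction on their size.

Let~$(g_j)_{j\in\Z}$ be independent, with~$g_j$ distributed as~$g(3^j\,\cdot)$; the sign of the index is opposite to that of~\cite{ABK}. We denote their law by~$\P$ and set
\[
H:=\sum_{j<0}\bigl(g_j-g_j(0)\bigr),\qquad h_N:=\sum_{j=0}^Ng_j .
\]
The series converges locally in~$C^{1,1}$, and the potential in~\eqref{e.sde} is~$\log\mathbf a=H+g_0-g_0(0)$. Let~$\bar a_N:=e^{-(N+1)\tau^2}$, which is the effective diffusivity computed in~\cite{ABK}, and put
\[
A_N:=e^{H+h_N},\qquad \mu_N:=\bar a_NA_N\,dx .
\]
Let~$\mathbf P^N_x$ be the law of the diffusion started at~$x$ with generator~$\bar a_N^{-1}(\Delta+\nabla\log A_N\cdot\nabla)$. Its Dirichlet form is~$\int A_N|\nabla u|^2$ on~$L^2(\mu_N)$. As a random measure,~$\mathbf P^N_x$ is distributed as the quenched law of~$(3^{-N}X_{3^{2N}t/\bar a_N})_{t\geq0}$ with~$X_0=3^Nx$. We write~$Z$ for the coordinate process,~$B_r(x):=x+(-r,r)^2$, and~$\sigma_r$ for the exit time of~$Z$ from~$B_r(Z_0)$.

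\subsection{The scaling limit}

\begin{theoremA}[Scaling limit in the subcritical phase]\label{t.A}
Let~$0<\gamma<2$. There are laws~$(\mathbf P_x)_{x\in\R^2}$, measurable with respect to the fields, which almost surely define a continuous, conservative, strong Markov process with the following properties.
\begin{enumerate}[label=(\roman*)]
\item \underline{Convergence}: Almost surely,~$\mathbf P^N_x\to\mathbf P_x$ weakly, locally uniformly in~$x$. In particular, the annealed laws of the rescaled processes converge.
\item \underline{Reversible measure}: Almost surely,~$\mu_N$ converges vaguely to a measure~$\mu$ which has full support, is singular with respect to Lebesgue measure, and is reversible for the limit.
\item \underline{Exact anomalous scaling}: There is~$C<\infty$ such that, for all~$x\in\R^2$ and~$r>0$,
\[
C^{-1}r^{\beta}\leq\E\bigl[\mathbf E_x[\sigma_r]\bigr]\leq Cr^{\beta}.
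\]
For each~$x$, almost surely,~$\mathbf P_x$-almost every path satisfies~$\sup_{s\leq t}|Z_s-Z_0|=t^{1/\beta+o(1)}$, both as~$t\downarrow0$ and as~$t\to\infty$.
\item \underline{Non-Gaussian marginals}: Almost surely, all transition laws~$\mathbf P_x[Z_t\in\cdot]$ with~$x\in\R^2$ and~$t>0$ have a density with respect to~$\mu$ and are singular with respect to every Gaussian law.
\end{enumerate}
If~$\gamma\geq2$, then~$\mathbf E^N_x[\sigma_r]\to0$ in probability for all~$x$ and~$r$, so no subsequence of the annealed laws converges on~$C([0,\infty),\R^2)$.
\end{theoremA}

\subsection{Convergence of the energies at every disorder}

The transition at~$\gamma=2$ comes from the measures~$\mu_N$ alone. A \textbf{condenser} is a pair~$\mathcal C=(F,U)$, where~$F$ is a nonempty compact subset of a bounded open set~$U$. Its capacity for a coefficient~$a$ is
\[
\cp_a(\mathcal C):=\inf\Bigl\{\int a|\nabla\phi|^2:\ \phi\in H^1_{\rm loc}\cap C,\ \phi\geq1\text{ on }F,\ \phi\leq0\text{ off }U\Bigr\}.
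\]
It is \textbf{polygonal} if~$F$ is a finite union of squares~$\ol B_r(x)$ with~$r$ and~$x$ rational, and~$U$ is the interior of such a union.

\begin{theoremA}[Convergence of the energies]\label{t.B}
Let~$\gamma>0$ be arbitrary.
\begin{enumerate}[label=(\roman*)]
\item \underline{Capacities}: For every polygonal~$\mathcal C$, the capacities~$\cp_{e^{h_N}}(\mathcal C)$ converge almost surely, and~$\E[\sup_N\cp_{e^{h_N}}(\mathcal C)^p]<\infty$ for every~$p\in\R$.
\item \underline{Limit form}: Almost surely, there is a local quadratic form, with domain dense in~$C_c(\R^2)$ and energy measures~$\Gamma(\phi)$, such that for every locally Lipschitz~$f$ the functionals~$\int e^{f+h_N}|\nabla\phi|^2$ converge to~$\int e^fd\Gamma(\phi)$ in the variational sense of Lemma~\ref{l.forms}.
\end{enumerate}
\end{theoremA}

\subsection{Overview of the proofs}

There are three main steps.
\begin{enumerate}
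\item \textbf{Tightness (Sections~\ref{s.planar}--\ref{s.tight}).} Let~$K$ be a high quantile of the capacity of an annulus. A square of side~$3^{-j}$ then carries at most a fraction~$e^{-cj/K}$ of the energy of a capacitary potential. The Poincar\'e inequality would bound the variance of the logarithm of the capacity by~$CK$, which is too weak to control~$K$. After averaging over translations, hypercontractivity gains a factor~$1/j$ at scale~$j$ and reduces the bound to~$C\log K$. With a crossing estimate, this gives~$\log K\leq C+C\sqrt{\log K}$, which bounds~$K$ however large~$C$ is.
\item \textbf{Uniqueness (Sections~\ref{s.forms}--\ref{s.unique}).} Two subsequential limits are comparable, with optimal constants~$c_-\leq c_+$. Blowing up nearly extremal potentials produces a new pair of limits for which both constants are attained locally. The functions attaining one of the constants form an algebra which is unaffected by changing finitely many fields. A zero--one law makes this algebra dense, and this forces~$c_-=c_+$. Duality shows that the common value is one.
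\item \textbf{The process (Sections~\ref{s.process}--\ref{s.limit}).} For~$\gamma<2$, the Green functions are bounded in~$L^2(\mu_N)$, uniformly in the pole and the cutoff. This gives uniform convergence of the resolvents and the existence of transition densities.
\end{enumerate}

\subsection{Comparison with previous work}

For the random walk driven by the discrete Gaussian free field, Biskup, Ding and Goswami~\cite{BDG} found the resistance and exit-time exponents at all temperatures, using duality and the crossing argument of Tassion~\cite{Tas}. For a smoothed free field, Ding and Wang~\cite{DW} proved tightness at small~$\gamma$, by an induction coupling energy decay with a variance bound. They suggested that resistances remain tight for all~$\gamma$ and that the walk has a transition governed by the chaos measure. Theorems~\ref{t.A} and~\ref{t.B} establish this picture, with convergence, for the model of~\cite{ABK}. Our tightness proof uses the same coupling as~\cite{DW}. We close it with Talagrand's logarithmic gain~\cite{Tal} and the averaging device of Benjamini, Kalai and Schramm~\cite{BKS}; see~\cite{Cha} for the Gaussian setting.

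Optimal comparison constants were used to prove uniqueness in~\cite{BBKT,GM}, and for this model in~\cite{ABK}. There, equality of the constants rests on approximation by affine functions, which uses weak disorder. Sections~\ref{ss.blowup}--\ref{ss.zeroone} replace that step. Our covering arguments are modeled on~\cite{DG,Dev,ABK}, and the passage from resolvents to path laws follows~\cite{ABK}. The use of uniform convergence for planar energies with unbounded coefficients appears in~\cite{BC}. No estimate from~\cite{ABK} is used.

Our argument needs both planarity and Gaussianity. It does not extend~\cite{ABK} when~$d\geq3$ or when the fields are not Gaussian, and it does not construct a limit on another time scale when~$\gamma\geq2$.

\subsection{Notation}

Distances are measured in the supremum norm, and~$B_r:=B_r(0)$. We set~$\A:=B_4\setminus\ol B_{1/2}$ and~$\A_0:=B_3\setminus\ol B_1$. A \textbf{coefficient} is a positive, locally Lipschitz function~$a$. We write~$\Gamma_a(u,v):=a\nabla u\cdot\nabla v\,dx$ and~$\Gamma_a(u):=\Gamma_a(u,u)$, and~$\mathcal E_a$ for the total mass of~$\Gamma_a$. Constants may depend on the law of~$g$ and on fixed geometric data, but never on the cutoff. Events defined by quantifying over functions are analytic or coanalytic, hence measurable for the completion of~$\P$.

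\section{Planar estimates}\label{s.planar}

In this section we estimate harmonic functions and Green functions of a fixed coefficient~$a$ in terms of capacities for~$a$ and~$1/a$.

\subsection{Capacity and modulus}

Capacities are invariant under dilations, and can be computed with smooth functions compactly supported in~$U$. For a polygonal condenser, the infimum is attained by the \textbf{potential}~$u$, which is continuous, equals one on~$F$ and zero off~$U$, and is~$a$-harmonic in between. Testing with functions of~$u$ shows that the image of~$\Gamma_a(u)$ under~$u$ is uniform on~$[0,1]$.

The \textbf{modulus}~$\md_a\mathcal P$ of a family of rectifiable curves is the infimum of~$\int a\rho^2$ over Borel functions~$\rho\geq0$ giving every curve of~$\mathcal P$ length at least one. Taking the maximum of two such functions gives
\begin{equation}\label{e.union}
\md_a(\mathcal P_1\cup\mathcal P_2)\leq\md_a\mathcal P_1+\md_a\mathcal P_2 .
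\end{equation}
If the union of any curves~$\pi_1\in\mathcal P_1,\dots,\pi_n\in\mathcal P_n$ contains a simple curve of~$\mathcal P$, then adding lengths gives
\begin{equation}\label{e.glue}
(\md_a\mathcal P)^{-1/2}\leq\sum_{l=1}^n(\md_a\mathcal P_l)^{-1/2}.
\end{equation}
We use the classical identities of extremal length; see~\cite{Ahl}, and~\cite{Oht} for weights. The capacity of~$(F,U)$ is the modulus of the curves from~$F$ to~$U^c$. The modulus of the horizontal crossings of a rectangle is the least energy on the rectangle of a function equal to~$0$ and~$1$ on the vertical sides. Finally,
\begin{equation}\label{e.dual}
\begin{aligned}
\cp_a(\ol B_r,B_s)\cdot\md_{1/a}\{\text{circuits in }B_s\setminus\ol B_r\}&=1,\\
\md_a\{\text{horizontal crossings}\}\cdot\md_{1/a}\{\text{vertical crossings}\}&=1,
\end{aligned}
\end{equation}
where a circuit is a Jordan curve surrounding the inner square. One inequality in~\eqref{e.dual} is the coarea formula, and the other follows by taking~$\rho=a|\nabla u|$ for the minimizer~$u$.

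Suppose that~$w\in H^1\cap C$ near~$\ol B_s\setminus B_r$ oscillates by at least~$t$ on every circuit. After mollification, the choice~$\rho=|\nabla w|/t$ gives
\begin{equation}\label{e.osc}
t^2\leq\cp_{1/a}(\ol B_r,B_s)\,\Gamma_a(w)(B_s\setminus\ol B_r).
\end{equation}
For~$R\geq1$, let~$\Lambda_R(a)$ be the supremum of~$\cp_a(F,U)$ over all condensers with~$U\subset B_R$ and~$\dist(F,U^c)\geq1/R$. Then
\begin{equation}\label{e.lower}
\cp_a(F,U)^{-1}\leq\Lambda_{6R}(1/a)\qquad\text{if }\ \ol B_{1/R}(x)\subset F\subset U\subset B_R .
\end{equation}
Indeed, with~$y=x+2Re_1$, every circuit in~$B_{2R+1/R}(y)\setminus\ol B_{2R}(y)$ meets both~$F$ and~$U^c$, so~\eqref{e.osc} applies with~$t=1$.

\subsection{Good scales}

A function~$u\in H^1\cap C$ is \textbf{tame} in a square~$B$ if~$u$ or~$-u$ is a weak subsolution of~$\nabla\cdot a\nabla$ in~$B$, and~$\osc_Vu=\osc_{\partial V}u$ for every Jordan domain~$V\Subset B$. Harmonic functions are tame. The potential of a polygonal condenser is tame in all squares below a size depending only on the condenser. Indeed, such a square meets at most one of~$F$ and~$U^c$ and contains no component of either, so the strong maximum principle applies.

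The pair~$(x,r)$ is \textbf{$K$-good} for~$a$, with factor~$s>0$, if the condensers~$(\ol B_r(x),B_{2r}(x))$ and~$(\ol B_{2r}(x),B_{3r}(x))$ have capacity at most~$K$ for both~$a/s$ and~$s/a$.

\begin{lemma}\label{l.good}
Let~$(0,r)$ be~$K$-good with factor~$s$, let~$u$ be tame in~$B_{4r}$, and let~$\nu=\Gamma_a(u)$. Then
\[
s\,(\osc_{B_{2r}}u)^2\leq K\nu(B_{3r}\setminus B_{2r}),\qquad
\nu(B_r)\leq K\nu(B_{3r}\setminus B_r),\qquad
\osc_{B_r}u\leq(1-e^{-2K})\osc_{B_{3r}}u .
\]
\end{lemma}

\begin{proof}
The first bound is~\eqref{e.osc}. We may assume that~$u$ is a subsolution. Testing with~$\chi(u-\inf_{B_{2r}}u)$, where~$\chi$ is the potential of~$(\ol B_r,B_{2r})$, gives
\[
\nu(B_r)\leq(\osc_{B_{2r}}u)\,(Ks)^{1/2}\nu(B_{2r}\setminus B_r)^{1/2},
\]
and hence the second bound. If~$w$ is a positive supersolution in~$B_{3r}$, then testing with~$\chi^2/w$ for cutoff functions~$\chi$ gives
\begin{equation}\label{e.log}
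\Gamma_a(\log w)(B_{2r})\leq4\cp_a(\ol B_{2r},B_{3r}).
\end{equation}
For~$w=\sup_{B_{3r}}u-u+\ep$, this and~\eqref{e.osc} yield~$\osc_{B_r}\log w\leq2K$. Letting~$\ep\downarrow0$ proves the third bound.
\end{proof}

\subsection{The Green function}

Set~$\lambda_j(x):=\Lambda_{54}\bigl(1/a(x+3^{-j}\,\cdot)\bigr)$ for~$j\in\Z$.

\begin{lemma}\label{l.green}
Let~$G$ be the Dirichlet Green function of~$-\nabla\cdot a\nabla$ in~$B_{3^m}(x)$ with pole~$x$. For~$n\geq-m$,
\[
G\leq2\sum_{j=-m}^n\lambda_j(x)\qquad\text{outside }B_{3^{-n-1}}(x).
\]
If~$m=0$, then~$G\geq\Lambda^{-1}e^{-2\Lambda}$ on~$B_{1/3}(x)$, where~$\Lambda:=\max_\pm\Lambda_3(a^{\pm1}(x+\cdot))$.
\end{lemma}

\begin{proof}
Take~$x=0$ and~$r_j=3^{-j}$. Let~$M_j$ and~$m_j$ be the maximum and minimum of~$G$ on~$\partial B_{r_j}$. The truncation of~$G$ between levels~$s<t$ has energy~$t-s$. By the maximum principle, each circuit in~$B_{r_{j+1}}\setminus\ol B_{r_{j+2}}$ contains a point where~$G\geq M_{j+1}$ and a point where~$G\leq m_{j+2}$. Applying~\eqref{e.osc} to a truncation gives~$M_{j+1}-m_{j+2}\leq\lambda_j$. Using a truncation as a competitor gives
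\[
m_{j+2}-M_j\leq\cp_a(\ol B_{r_{j+2}},B_{r_j})^{-1}\leq\lambda_j,
\]
by~\eqref{e.lower}. Summing over~$j$, starting from~$M_{-m}=0$, proves the upper bound.

For~$m=0$, let~$M:=\max_{\partial B_{2/3}}G$. Testing the equation with the potential of~$(\ol B_{2/3},B_1)$ gives~$1\leq M\Lambda$. The same observation on circuits, with~\eqref{e.osc} and~\eqref{e.log} for~$w=G\wedge M$, gives~$\log(M/\inf_{B_{1/3}}G)\leq2\Lambda$.
\end{proof}

\section{Tightness at every disorder}\label{s.tight}

In this section we prove that the logarithms of the capacities are relatively compact in~$L^2(\P)$. The parameter~$\gamma>0$ is arbitrary until Section~\ref{s.process}.

\subsection{Independence between scales}

Let~$\Theta_{k,z}$ replace each~$g_j$ by~$g_{j+k}(z+3^{-k}\,\cdot)$. This map preserves~$\P$, and for~$1\leq k\leq N$,
\begin{equation}\label{e.zoom}
h_N(z+3^{-k}\,\cdot)=h_{k-1}(z)+f_{k,z}+h_{N-k}\circ\Theta_{k,z},\qquad f_{k,z}:=h_{k-1}(z+3^{-k}\,\cdot)-h_{k-1}(z).
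\end{equation}
An event is \textbf{local} if it is determined by the restrictions of~$(g_j)_{j\geq0}$ to~$\A$. Let~$\mathcal W$ be the set of~$L$-Lipschitz functions on~$\R^2$ bounded by~$L$, with~$L$ fixed by the next lemma. We write~$f_{k,z}\in\mathcal W$ if~$f_{k,z}$ agrees on~$B_4$ with such a function.

\begin{lemma}\label{l.scales}
There are~$p_0\in(0,1)$ and~$L,C<\infty$ with the following property. Let~$R\geq1$, and let~$\mathcal B_1,\dots,\mathcal B_n$ be local events of probability at most~$p_0$. Outside an event of probability~$CR^23^{-n}$, for every~$z\in3^{-n}\Z^2\cap B_R$, all but at most~$n/100$ of the indices~$1\leq k\leq n$ satisfy~$\Theta_{k,z}\omega\notin\mathcal B_k$ and~$f_{k,z}\in\mathcal W$.
\end{lemma}

\begin{proof}
Fix~$z$. If~$k'\geq k+3$, then the distance between~$z+3^{-k}\A$ and~$z+3^{-k'}\A$ exceeds the range of every~$g_j$ with~$j\geq k'$. The events~$\{\Theta_{k,z}\omega\in\mathcal B_k\}$ are therefore independent within each residue class modulo three. More than~$n/200$ of them occur with probability at most~$3\cdot2^np_0^{n/600}$, which is at most~$3\cdot27^{-n}$ for small~$p_0$.

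The variables~$Y_j:=3^{-j}\sup_{B_{4\cdot3^{-j}}(z)}|\nabla g_j|$ are independent and identically distributed, with Gaussian tails, and~$\sum_{k=1}^n\sup_{B_4}|\nabla f_{k,z}|\leq\sum_{j=0}^{n-1}Y_j$. For large~$L$, the last sum is at most~$Ln/1600$ outside an event of probability~$27^{-n}$. Then~$\sup_{B_4}|\nabla f_{k,z}|\leq L/8$ for all but~$n/200$ indices. A union bound over~$z$ completes the proof.
\end{proof}

Let~$\kappa_N$ be the largest of the four capacities of~$(\ol B_1,B_2)$ and~$(\ol B_2,B_3)$ for~$e^{h_N}$ and~$e^{-h_N}$. It is local. By~\eqref{e.zoom},
\begin{equation}\label{e.isgood}
\kappa_{N-k}\circ\Theta_{k,z}\leq K,\ \ f_{k,z}\in\mathcal W
\ \implies\ (z,3^{-k})\text{ is }e^LK\text{-good for }e^{h_N}\text{ with factor }e^{h_{k-1}(z)}.
\end{equation}

\subsection{A crossing estimate}

The geometry in the next proof is Tassion's~\cite{Tas}. Scale invariance replaces his search for good scales.

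\begin{lemma}\label{l.rsw}
For~$0<r<s$, there is~$c>0$ such that~$\P[\cp_{e^{h_N}}(\ol B_r,B_s)\leq1/c]\geq c$ for all~$N$.
\end{lemma}

\begin{proof}
Write~$\md$ for~$\md_{e^{h_N}}$. Call a family~$\mathcal P$ of curves in a fixed bounded set \textbf{likely} if~$\P[\md\mathcal P\geq c]\geq c$. The family may depend on~$N$, but~$c>0$ may not. This property is invariant under translations and symmetries of the square. By~\eqref{e.union}, if a union of boundedly many families is likely, then so is one of them.

\step1 We show that~$\frac13\mathcal P$ is likely whenever~$\mathcal P$ is. Using a nearly optimal~$\rho$ for~$e^{h_{N-1}}$, with~$h_{-1}=0$, gives
\[
\E[\md\mathcal P\mid h_{N-1}]\leq e^{\tau^2}\md_{e^{h_{N-1}}}\mathcal P .
\]
By Markov's inequality,~$\md_{e^{h_{N-1}}}\mathcal P\geq c'$ with probability at least~$c'$. This modulus has the law of~$\md_{e^{h_N-g_0}}\frac13\mathcal P$. The field~$g_0$ is independent of the latter, and is bounded by a constant on the relevant set with probability at least~$1/2$.

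\step2 We show that gluing boundedly many likely families as in~\eqref{e.glue} gives a likely family. Since~$\mathsf c$ is positive near zero and compactly supported, the sum~$\cov(h_N(x),h_N(y))=\sum_{j=0}^N\mathsf c(3^j(x-y))$ has boundedly many negative terms. Hence~$h_N+C\xi$ has nonnegative covariances, where~$\xi$ is an independent standard Gaussian variable. By Pitt's theorem~\cite{Pit}, increasing events for such a field are positively correlated. With probability at least~$c$, all the moduli for~$e^{h_N+C\xi}$ are therefore at least~$c$. It remains to discard an event~$\{\xi>C'\}$ of probability at most~$c/2$.

\step3 We cross one rectangle in its long direction. Let~$S=[-1,1]^2$, and let~$\mathcal H(I)$ be the family of curves in~$S$ from the left side to~$\{1\}\times I$. By~\eqref{e.dual} and symmetry,~$\md\mathcal H([-1,1])$ has the law of its reciprocal. Thus~$\P[\md\mathcal H([0,1])\geq1/2]\geq1/4$. For each~$\alpha\in(0,1]$, one of~$\mathcal H([0,\alpha])$ and~$\mathcal H([\alpha,1])$ therefore has modulus at least~$1/4$ with probability at least~$1/8$. The first family has this property for~$\alpha=1$, but not for small~$\alpha$, since its modulus tends to zero at fixed~$N$. Let~$\alpha$ be the largest power of~$1/2$ for which it fails. Then~$\mathcal H([0,2\alpha])$ and~$\mathcal H([\alpha,1])$ are likely. So is~$\mathcal H(I)$ for some interval~$I\subset[0,2\alpha]$ of length~$2\alpha/3$.

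Take a curve from~$\frac13\mathcal H([\alpha,1])$, one from each of its three images under reflections in the axes, and a vertical crossing of~$\frac13S$. Their union~$Y\subset\frac13S$ is connected. It touches each vertical side of~$\frac13S$ at a height at least~$\alpha/3$ and at a height at most~$-\alpha/3$. Translate~$\mathcal H(I)$ so that its target is~$\{1/3\}\times[-\alpha/3,\alpha/3]$. Its curves start on~$\{x_1=-5/3\}$ and stay in~$\{x_1\leq1/3\}$, so they meet~$Y$. The same holds for its mirror image in the vertical axis. The seven curves contain a horizontal crossing of a fixed rectangle of width~$10/3$ and height~$7/3$. By Steps~1 and~2, such crossings are likely.

Gluing translates and rotations of these crossings, and shrinking them by Step~1, shows that circuits in~$B_s\setminus\ol B_r$ are likely. We conclude by~\eqref{e.dual}, since~$-h_N$ has the law of~$h_N$.
\end{proof}

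\subsection{Closing the estimate}

We use two standard facts about a continuous centered Gaussian field~$h$ on a compact set; see~\cite{Cha} for the finite-dimensional statements, from which they follow by approximation. Let~$h^t:=th+\sqrt{1-t^2}\,\tilde h$, with~$\tilde h$ an independent copy. If~$T$ is Lipschitz for the supremum norm and its G\^ateaux derivative is a measure~$\nu$, then
\begin{equation}\label{e.cov}
\var T(h)=\int_0^1\E\iint\cov(h(x),h(y))\,\nu(dx)\,\nu^t(dy)\,dt,
\end{equation}
where~$\nu$ and~$\nu^t$ are evaluated at~$h$ and~$h^t$. Hypercontractivity states that~$\E[\Phi(h)\Psi(h^t)]\leq\|\Phi\|_{1+t}\|\Psi\|_{1+t}$.

\begin{proposition}\label{p.tight}
For every polygonal~$\mathcal C$, the sequence~$T_N:=\log\cp_{e^{h_N}}(\mathcal C)$ is relatively compact in~$L^2(\P)$.
\end{proposition}

\begin{proof}
Let~$K_N$ be the least~$K\geq3$ such that~$\P[\kappa_n>K]\leq p_0$ for all~$0\leq n\leq N$. Below,~$Q$ ranges over a grid of squares of side~$3^{-j}$.

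\step1 We bound the energy of small squares. The map~$h\mapsto\log\cp_{e^h}(\mathcal C)$ is~$1$-Lipschitz, and its derivative is the probability measure~$\nu=\Gamma_{e^h}(u)/\cp_{e^h}(\mathcal C)$, with~$u$ the potential. Take~$h=h_N$ and~$j\leq N$, and apply Lemma~\ref{l.scales} with~$n=j$ and~$\mathcal B_k=\{\kappa_{N-k}>K_N\}$. By~\eqref{e.isgood} and Lemma~\ref{l.good}, each sufficiently small good radius satisfies~$\nu(B_r(z))\leq e^{-c/K_N}\nu(B_{3r}(z))$. Hence, with~$c\leq1$,
\begin{equation}\label{e.decay}
\E\Bigl[\sup_x\nu\bigl(B_{3^{-j}/2}(x)\bigr)\Bigr]\leq Ce^{-cj/K_N}.
\end{equation}

\step2 We estimate an averaged capacity. Let~$\ol T$ be the average of~$\log\cp_{e^{h_N}}(y+\mathcal C)$ over~$y\in B_{1/5}$. Its derivative~$\ol\nu$ is the average of the corresponding probability measures. Stationarity gives~$\E\ol\nu(Q)\leq|Q|/|B_{1/5}|$. Together with~\eqref{e.decay}, this yields
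\[
\sum_Q\|\ol\nu(Q)\|_1^2\leq C9^{-j},\qquad\sum_Q\|\ol\nu(Q)\|_2^2\leq Ce^{-cj/K_N}.
\]
The covariance of~$g_j$ couples each~$Q$ with boundedly many squares. We apply~\eqref{e.cov}, hypercontractivity, and H\"older's inequality with~$\theta=(1-t)/(1+t)$:
\begin{align*}
\var\ol T&\leq C\sum_{j=0}^N\int_0^1\sum_Q\|\ol\nu(Q)\|_{1+t}^2\,dt
\leq C\sum_{j=0}^N\int_0^19^{-j\theta}e^{-cj(1-\theta)/K_N}\,dt\\
&\leq C\sum_{j\geq0}\frac{e^{-cj/K_N}}{j+1}\leq C\log K_N .
\end{align*}

\step3 We show that~$K_*:=\sup_NK_N$ is finite. Take~$\mathcal C=(\ol B_{s+1/5},B_{s+4/5})$ with~$s\in\{1,2\}$. Then
\[
\log\cp_{e^{h_N}}(\ol B_s,B_{s+1})\leq\ol T\leq\log\cp_{e^{h_N}}(\ol B_{s+2/5},B_{s+3/5}).
\]
By Lemma~\ref{l.rsw},~$\P[\ol T\leq C]\geq c$. Chebyshev's inequality gives first~$\E\ol T\leq C+C\sqrt{\log K_N}$, and then, with a larger constant,
\[
\P\bigl[\log\kappa_N>C+C\sqrt{\log K_N}\bigr]\leq p_0 .
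\]
Since~$K_N$ is nondecreasing, it follows that~$\log K_N\leq C+C\sqrt{\log K_N}$. Thus~$K_*<\infty$.

\step4 We prove compactness. For any polygonal~$\mathcal C$, apply~\eqref{e.cov} to~$h_N$, and to~$h_N-h_n$ conditionally on~$h_n$. The Cauchy--Schwarz inequality and~\eqref{e.decay} give
\begin{equation}\label{e.condvar}
\var T_N\leq C,\qquad\|T_N-\E[T_N\mid h_n]\|_2^2\leq Ce^{-cn}\quad(n\leq N).
\end{equation}
For a square annulus, Lemma~\ref{l.rsw} now bounds the positive part of~$T_N$ in~$L^2$. By~\eqref{e.union},~$\Lambda_R$ is at most a finite sum of capacities of small square annuli, so~$\log^+\Lambda_R(e^{\pm h_N})$ is bounded in~$L^2$. By~\eqref{e.lower}, so is~$T_N$ for every~$\mathcal C$.

Finally,~$\E[T_N\mid h_n]=\Phi_N(h_n)$, where the functions~$\Phi_N$ are~$1$-Lipschitz on~$C(\ol U)$ and~$\Phi_N(0)$ is bounded for fixed~$n$. By a diagonal argument and dominated convergence,~$(\Phi_N(h_n))_{N\geq n}$ is relatively compact in~$L^2$. The conclusion follows from~\eqref{e.condvar}.
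\end{proof}

From now on we fix~$K:=e^LK_*$.

\section{Subsequential limit forms}\label{s.forms}

In this section we show that convergence of the capacities determines a limiting energy. A sequence~$(a_i)$ of coefficients is \textbf{convergent} if:
\begin{enumerate}[label=(\alph*)]
\item for every polygonal~$\mathcal C$, both~$\cp_{a_i}(\mathcal C)$ and~$\cp_{1/a_i}(\mathcal C)$ have limits in~$(0,\infty)$;
\item for every~$R$, there are~$K'$ and arbitrarily large~$n$ such that, for all large~$i$ and all~$z\in3^{-n}\Z^2\cap B_R$, the pair~$(z,3^{-k})$ is~$K'$-good for~$a_i$ for at least~$n/2$ indices~$1\leq k\leq n$.
\end{enumerate}
Every sequence of cutoffs tending to infinity has a subsequence along which~$(e^{h_{N_i}})$ is almost surely convergent. Indeed, Proposition~\ref{p.tight} gives~(a). By Lemma~\ref{l.scales} and Fatou's lemma, outside an event of probability~$CR^23^{-n}$, condition~(b) at level~$n$ holds with~$K$ for infinitely many~$i$. By~(a), it then holds with~$2K$ for all large~$i$, and the Borel--Cantelli lemma applies.

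By~(b) and Lemma~\ref{l.good}, a bounded sequence of functions which are tame for~$a_i$ in a fixed square is locally equicontinuous there. By~(a) and~\eqref{e.osc},~$a_i$-harmonic functions of bounded energy in a connected open set are locally bounded after subtracting constants. They are therefore locally precompact modulo constants.

Write~$\phi_i\rightharpoonup\phi$ if the~$\phi_i\in H^1\cap C$ are supported in a common compact set, converge uniformly to~$\phi$, and have~$\mathcal E_{a_i}(\phi_i)$ bounded.

\begin{lemma}\label{l.forms}
Let~$(a_i)$ be convergent. There are a dense subalgebra~$\mathcal D\subset C_c(\R^2)$ and a nonnegative symmetric bilinear map~$\Gamma$ from~$\mathcal D\times\mathcal D$ to the finite signed measures, with total mass~$\mathscr E$, such that the following statements hold, also along subsequences.
\begin{enumerate}[label=(\roman*)]
\item If~$\phi_i\rightharpoonup\phi$, then~$\phi\in\mathcal D$ and~$\Gamma(\phi)(V)\leq\liminf\Gamma_{a_i}(\phi_i)(V)$ for every open~$V$.
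\item Every~$\phi\in\mathcal D$ has a \textbf{recovery sequence}:~$\phi_i\rightharpoonup\phi$ and~$\mathcal E_{a_i}(\phi_i)\to\mathscr E(\phi)$. It can be chosen to vanish wherever~$\phi$ does.
\item Let~$\phi_i\rightharpoonup\phi$ and~$\psi_i\rightharpoonup\psi$. If~$(\phi_i)$ is a recovery sequence, then~$\Gamma_{a_i}(\phi_i,\psi_i)\to\Gamma(\phi,\psi)$ weakly. If~$\phi_i$ is~$a_i$-harmonic in~$V$, then this convergence holds vaguely in~$V$.
\item The map~$\Gamma$ satisfies the product and chain rules, and~$\Gamma(\phi)$ vanishes on open sets where~$\phi$ is constant.
\item The potentials of a polygonal condenser~$(F,U)$ form a recovery sequence for the unique minimizer of~$\mathscr E$ among functions equal to one on~$F$ and zero off~$U$.
\item If locally Lipschitz functions~$f_i$ converge locally uniformly to~$f$, then~$(e^{f_i}a_i)$ is convergent, with domain~$\mathcal D$ and energy measures~$e^f\Gamma$.
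\item If~$(a_i')$ is convergent and~$\lim\cp_{a_i'}\leq c\lim\cp_{a_i}$ on polygonal condensers, then~$\mathcal D\subset\mathcal D'$ and~$\Gamma'(\phi)\leq c\,\Gamma(\phi)$ for~$\phi\in\mathcal D$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step1 We construct~$\mathscr E$. Let~$\phi\in C_c(\R^2)$ and~$0<\delta<1/4$. For each sign and each~$k\geq0$ such that~$\{\pm\phi\geq(k+1)\delta\}\neq\emptyset$, choose a polygonal condenser with
\begin{gather*}
\{\pm\phi\geq(k+1)\delta\}\subset F\subset\{\pm\phi>(k+1)\delta-\delta^2\},\\
\{\pm\phi\geq k\delta+\delta^2\}\subset U\subset\{\pm\phi>k\delta\}.
\end{gather*}
Let~$\phi_i^\delta$ be the sum of their~$a_i$-potentials, each multiplied by~$\pm\delta$. It is within~$\delta$ of~$\phi$ and vanishes wherever~$\phi$ does. The sets~$U\setminus F$ are disjoint, so~$\mathcal E_{a_i}(\phi_i^\delta)$ is~$\delta^2$ times the sum of the capacities, and converges to a limit~$S_\delta(\phi)$. If~$\|\psi-\phi\|_\infty\leq\delta^2$, then the truncations of~$\pm\psi$ between~$k\delta+2\delta^2$ and~$(k+1)\delta-2\delta^2$ give competitors for these capacities. Hence
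\[
\mathcal E_{a_i}(\psi)\geq(1-4\delta)^2\mathcal E_{a_i}(\phi_i^\delta).
\]
In particular,~$S_{\delta'}\geq(1-4\delta)^2S_\delta$ for~$\delta'\leq\delta^2$, so~$\mathscr E(\phi):=\lim_{\delta\downarrow0}S_\delta(\phi)$ exists, and is positive unless~$\phi=0$. Let~$\mathcal D:=\{\mathscr E<\infty\}$. The last display gives~(i) for~$V=\R^2$, and a diagonal choice of~$\delta$ gives~(ii). These two facts show that~$\mathcal D$ is an algebra. It is dense because~$(\phi_i^\delta)_i$ is equicontinuous.

\step2 We construct~$\Gamma$. Call~$\phi_i\rightharpoonup\phi$ \textbf{stable in}~$V$ if~$\int\chi\,d\Gamma_{a_i}(\phi_i,\psi_i)\to0$ for all~$\chi\in C_c(V)$ and all~$\psi_i\rightharpoonup0$. Recovery sequences are stable in~$\R^2$, and sequences harmonic in~$V$ are stable in~$V$. Indeed, in both cases~$\mathcal E_{a_i}(\phi_i,\chi_i^\delta\psi_i)\to0$; for a recovery sequence, this follows by applying Step~1 to~$\phi_i+t\chi_i^\delta\psi_i$ for small~$t$ of either sign. The term containing~$\psi_i\nabla\chi_i^\delta$ tends to zero, and we then let~$\delta\downarrow0$.

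The difference of two sequences stable in~$V$ with the same limit has vanishing energy on compact subsets of~$V$. Thus the sequences stable in~$\R^2$ are exactly the recovery sequences. This class is therefore closed under sums, products, and composition with~$C^1$ functions vanishing at zero. By polarization,~$\mathcal E_{a_i}$ converges on pairs of recovery sequences. The identity
\[
\int\chi_i\,d\Gamma_{a_i}(\phi_i)=\mathcal E_{a_i}(\phi_i,\chi_i\phi_i)-\tfrac12\mathcal E_{a_i}(\chi_i,\phi_i^2)
\]
and the density of~$\mathcal D$ show that~$\Gamma_{a_i}(\phi_i)$ has a weak limit~$\Gamma(\phi)$, independent of the recovery sequence. Stability gives~(iii), and~(i) follows from~(iii) by the Cauchy--Schwarz inequality. The product and chain rules pass to the limit. If~$\phi=b$ on~$V$, then~$\chi\phi=b\chi$ for every~$\chi\in\mathcal D$ supported in~$V$, and the product rule gives~$\chi\Gamma(\phi)=0$. This proves~(iv).

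\step3 We prove the remaining statements. The potentials are precompact, and any limit~$u$ satisfies~$\mathscr E(u)\leq\lim\cp_{a_i}$. Conversely, a recovery sequence for any competitor~$\phi$ gives~$\lim\cp_{a_i}\leq\mathscr E(\phi)$. This proves~(v). In~(vi), condition~(b) and the relation~$\rightharpoonup$ are unaffected by the weights. By~(i) and~(iii), the form~$\int e^fd\Gamma$ satisfies the lower bound and has the same recovery sequences. The argument for~(v), applied to~$(e^{f_i}a_i)$ and to its reciprocal, then gives~(a). In~(vii), Step~1 gives~$\mathscr E'\leq c\,\mathscr E$. As in~\cite{ABK}, we localize this inequality by letting~$k\to\infty$ in
\[
k^{-2}\bigl(\mathscr E(\chi\sin k\phi)+\mathscr E(\chi\cos k\phi)\bigr)=\int\chi^2d\Gamma(\phi)+k^{-2}\mathscr E(\chi),\qquad\chi\in\mathcal D,
\]
and in the same identity for~$\mathscr E'$.
\end{proof}

We apply the lemma to locally defined functions after multiplying them by the potentials of a polygonal condenser, chosen to equal one on the region of interest.

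\section{Uniqueness of the limit form}\label{s.unique}

In this section we prove Theorem~\ref{t.B}. We show that two subsequential limits are comparable, then proportional, then equal, and finally that the convergence is almost sure.

\subsection{Comparison of two cutoffs}\label{ss.tiles}

Fix a polygonal~$\mathcal C=(F,U)$ with~$U\subset B_{R-10}$, and~$0<\ep\leq1/2$. Let~$a=e^{h_N}$ and~$a'=e^{h_M}$, let~$u$ be the~$a$-potential, and set
\[
\nu:=\cp_a(\mathcal C)^{-1}\Gamma_a(u)+\ep|B_R|^{-1}\mathbf 1_{B_R}\,dx .
\]
A \textbf{tile} consists of open sets~$V\Subset V^+$ and a function~$\rho\geq0$ with the following property: the~$\rho$-length of any curve started in~$V$ and stopped on leaving~$V^+$ is at least the absolute difference of the values of~$u$ at its ends. Its \textbf{cost} is~$\cp_a(\mathcal C)^{-1}\int a'\rho^2$. If the sets~$V$ of finitely many tiles cover~$\ol U$, and~$\osc_{V^+}u\leq\ep$ for each, then
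\begin{equation}\label{e.tiles}
(1-\ep)^2\cp_{a'}(\mathcal C)\leq\cp_a(\mathcal C)\cdot(\text{total cost}).
\end{equation}
Indeed, a curve from~$F$ to~$U^c$ splits into consecutive pieces of this kind and a final piece on which~$u$ changes by at most~$\ep$. Its length for the maximum of the functions~$\rho$ is thus at least~$1-\ep$.

Let~$D:=3^{1000}$. Call~$(z,r)$ \textbf{usable} if it is~$K$-good for~$a$ and~$a'$ with a common factor,~$u$ is tame with oscillation less than~$\ep$ in~$B_{4r}(z)$, and~$\nu(B_{27r}(z))\leq D\nu(B_{r/3}(z))$. For large~$n\leq\min\{N,M\}$, outside an event of probability~$C3^{-n}$,
\begin{equation}\label{e.usable}
\begin{gathered}
\text{for each }z\in3^{-n}\Z^2\cap B_{R-9},\text{ the pair }(z,3^{-k})\text{ is usable}\\
\text{for all but }n/20\text{ of the indices }k\in[n/2,n-1].
\end{gathered}
\end{equation}
Goodness follows from Lemma~\ref{l.scales} and~\eqref{e.isgood}. The oscillation bound follows by applying Lemma~\ref{l.good} at the good indices below~$n/2$. The product over~$1\leq k<n$ of the mass ratios is at most~$(2/\nu(B_{3^{-n}}(z)))^4\leq C3^{8n}$, so at most~$n/100$ of them exceed~$D$.

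A usable pair gives the tile~$V=B_r(z)$,~$V^+=B_{2r}(z)$,~$\rho=(\osc_{V^+}u)|\nabla\chi|$, with~$\chi$ a smooth near-minimizer for~$\cp_{a'}(\ol V,V^+)$. By Lemma~\ref{l.good}, its cost is at most~$2K^2D\nu(B_{r/3}(z))$. Given~$S\subset\ol U$, choose a usable radius at each grid point within~$3^{-n}/2$ of~$S$, and apply the finite Vitali lemma to the squares~$B_{r/3}(z)$. We find that
\begin{equation}\label{e.crude}
S\text{ is covered by tiles of total cost at most }2K^2D\,\nu\bigl(\{\dist(\cdot,S)<3^{-n/2}\}\bigr).
\end{equation}
Taking~$S=\ol U$ and~$\ep=1/2$ gives~$\P[\cp_{a'}(\mathcal C)>C_0\cp_a(\mathcal C)]\leq C3^{-n}$, where~$C_0:=16K^2D$ does not depend on~$\mathcal C$.

Now fix~$N_i,M_i\to\infty$ such that~$a_i=e^{h_{N_i}}$ and~$a_i'=e^{h_{M_i}}$ are almost surely convergent. Denote the limit capacities by~$\cp,\cp'$ and the energy measures by~$\Gamma,\Gamma'$. Let~$c_-\leq c_+$ be the optimal deterministic constants such that, almost surely,~$c_-\cp\leq\cp'\leq c_+\cp$ on all polygonal condensers. They lie in~$[C_0^{-1},C_0]$. By Lemma~\ref{l.forms}(vii), the domains agree and~$c_-\Gamma\leq\Gamma'\leq c_+\Gamma$.

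\subsection{Blow-up of nearly extremal potentials}\label{ss.blowup}

Fix~$\zeta\in C_c(\A)$ with values in~$[0,1]$ and equal to one on~$\A_0$. Let~$\mathcal A_\ep(N,M;c)$ be the local event that there exist~$f\in\mathcal W$ and~$u,u',w\in H^1(\A)\cap C(\A)$ with the following properties. With~$b=e^{f+h_N}$ and~$b'=e^{f+h_M}$, the function~$u$ is~$b$-harmonic,~$u'$ is~$b'$-harmonic, and
\begin{gather*}
\int\zeta\,d\Gamma_b(u)=1,\qquad\Gamma_b(u)(\A)+\Gamma_{b'}(u')(\A)\leq D_1,\\
\Bigl|\int\zeta\,d\Gamma_{b'}(u')-c\Bigr|+\Gamma_b(w)(\A)+\|u-u'-w\|_\infty^2\leq\ep .
\end{gather*}
The constant~$D_1$ is fixed in the next proof and depends only on~$K$. The point of the lemma is that its probability bound does not depend on~$\ep$.

\begin{lemma}\label{l.blow}
For every~$\ep>0$, all large~$n$, and all~$i$ large depending on~$n$, more than~$n/2$ indices~$1\leq k\leq n$ satisfy~$\P[\mathcal A_\ep(N_i-k,M_i-k;c_+)]>p_0$.
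\end{lemma}

\begin{proof}
Let~$\delta\in(0,1)$. By optimality, there is a polygonal~$\mathcal C=(F,U)$ such that~$\cp'(\mathcal C)\geq(c_+-\delta)\cp(\mathcal C)$ with some probability~$q>0$.

\step1 We select a point. Work on this event, let~$u,u'$ be the two limit potentials, and set~$w=u-u'$,~$\nu=\Gamma(u)$ and~$\nu'=\Gamma'(u')$. Minimality gives~$\mathscr E'(w)=\mathscr E'(u)-\mathscr E'(u')$. Hence the nonnegative measure
\[
\varsigma:=\Gamma'(w)+c_+\Gamma(u)-\Gamma'(u)
\]
has mass~$c_+\cp(\mathcal C)-\cp'(\mathcal C)\leq\delta\nu(\R^2)$. The image of~$\nu$ under~$u$ is uniform, so~$\nu$ is carried by~$\{0<u<1\}$. By differentiation of measures, there is a point~$x\in U\setminus F$ such that, for all small~$r$,
\[
\varsigma(B_r(x))\leq2\delta\,\nu(B_r(x))\qquad\text{and}\qquad\nu(B_r(x))\geq r^3 .
\]
Let~$n$ be large and let~$z\in3^{-n}\Z^2$ be nearest to~$x$. By the second bound and telescoping, all but~$n/100$ of the radii~$r=3^{-k}$,~$1\leq k\leq n$, satisfy~$\nu(B_{9r}(x))\leq D\nu(B_{r/3}(x))\leq D\nu(B_r(z))$ and~$B_{9r}(x)\subset U\setminus F$, together with the first bound at~$9r$. For these radii, the Cauchy--Schwarz inequality gives
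\[
\bigl(|\nu'-c_+\nu|+\Gamma(w)\bigr)(B_{9r}(x))\leq C\sqrt\delta\,\nu(B_r(z)).
\]
Here and in Step~2,~$C$ depends only on~$K$.

\step2 We return to finite cutoffs. Let~$u_i,u_i'$ be the potentials for~$a_i,a_i'$, with energy measures~$\nu_i,\nu_i'$, and let~$(w_i)$ be a recovery sequence for~$w$ with respect to~$(a_i)$. Write~$\zeta_r=\zeta((\cdot-z)/r)$. By Lemma~\ref{l.forms}, for large~$i$ the same radii satisfy~$(\nu_i+\nu_i')(B_{4r}(z))\leq C\nu_i(B_r(z))$ and
\[
\Bigl|\int\zeta_r\,d(\nu_i'-c_+\nu_i)\Bigr|+\Gamma_{a_i}(w_i)(B_{4r}(z))+e^{h_{k-1}(z)}\|u_i-u_i'-w_i\|_\infty^2\leq C\sqrt\delta\,\nu_i(B_r(z)).
\]
If~$(z,r)$ is~$K$-good for~$a_i$, then~$0<\nu_i(B_r(z))\leq K\int\zeta_r\,d\nu_i$ by Lemma~\ref{l.good}. Set~$D_1:=CK$, and choose~$\delta$ with~$CK\sqrt\delta\leq\ep$. Rescale by~\eqref{e.zoom} and multiply the three functions by a common constant. For these radii we obtain
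\begin{equation}\label{e.implies}
(z,3^{-k})\text{ is }K\text{-good for }a_i\text{ and }f_{k,z}\in\mathcal W\ \implies\ \Theta_{k,z}\omega\in\mathcal A_\ep(N_i-k,M_i-k;c_+).
\end{equation}

\step3 We count scales. By Fatou's lemma, for large~$n$ and then large~$i$, there is probability at least~$q/2$ that some~$z\in3^{-n}\Z^2\cap U$ satisfies~\eqref{e.implies} for all but~$n/100$ indices. Apply Lemma~\ref{l.scales} twice. First take~$\mathcal B_k=\{\kappa_{N_i-k}>K_*\}$. Then take~$\mathcal B_k$ to be the event~$\mathcal A_\ep(N_i-k,M_i-k;c_+)$ if its probability is at most~$p_0$, and the empty event otherwise. For large~$n$, the exceptional events have total probability less than~$q/2$. Thus some~$\omega$ and~$z$ satisfy the conclusion of~\eqref{e.implies} for at least~$0.98n$ indices, of which at most~$0.01n$ correspond to events of probability at most~$p_0$.
\end{proof}

\begin{lemma}\label{l.extremal}
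There are two sequences of cutoffs giving almost surely convergent coefficients, with common domain~$\hat{\mathcal D}$ and energy measures~$\hat\Gamma,\hat\Gamma'$, such that
\[
\Pi_+:=c_+\hat\Gamma-\hat\Gamma'\qquad\text{and}\qquad\Pi_-:=\hat\Gamma'-c_-\hat\Gamma
\]
are nonnegative and the following holds with~$O:=\{\zeta>0\}$. For each sign, with positive probability, there are~$f\in\mathcal W$ and~$u\in\hat{\mathcal D}$ such that
\begin{equation}\label{e.extremal}
\hat\Gamma(u)(O)>0,\qquad\Pi_\pm(u)(O)=0,\qquad\int e^fd\hat\Gamma(u,\psi)=0\ \text{ for all }\psi\in\hat{\mathcal D}\cap C_c(O).
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma~\ref{l.blow} with~$\ep=1/\ell$ to both orderings of the two sequences. For some~$n$ and all large~$i$, there is a common index~$k\leq n$ such that both
\[
\mathcal A_{1/\ell}(N_i-k,M_i-k;c_+)\qquad\text{and}\qquad\mathcal A_{1/\ell}(M_i-k,N_i-k;1/c_-)
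\]
have probability larger than~$p_0$. For fixed~$k$, the ratio of the capacities at cutoffs~$M_i-k$ and~$N_i-k$ converges almost surely to a limit in~$[c_-,c_+]$. This follows from Lemma~\ref{l.forms}(v),(vi) with the weight~$e^{-h_{k-1}}$, and rescaling. Choose~$i$ so large that these cutoffs exceed~$\ell$ and that, with probability at least~$1-1/\ell$, the ratios for the first~$\ell$ polygonal condensers lie within~$1/\ell$ of~$[c_-,c_+]$. This defines two sequences of cutoffs indexed by~$\ell$. Pass to a subsequence along which both are almost surely convergent. Then~$\Pi_\pm\geq0$ by Lemma~\ref{l.forms}(vii).

With probability at least~$p_0$, the first event occurs for infinitely many~$\ell$. Along a subsequence of these, and after subtracting constants, the functions~$f_\ell,u_\ell,u_\ell'$ converge locally uniformly to~$f,u,u'$, and~$w_\ell\to u-u'$. Cut these functions off away from the support of~$\zeta$. Lemma~\ref{l.forms}(iii),(vi) gives the last identity in~\eqref{e.extremal}, as well as
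\[
\int\zeta e^fd\hat\Gamma(u)=1,\qquad\int\zeta e^fd\hat\Gamma'(u')=c_+ .
\]
By parts~(i) and~(iv) of that lemma,~$u-u'$ has no energy in~$O$. Hence~$\int\zeta e^fd\Pi_+(u)=0$, which proves~\eqref{e.extremal} for the plus sign. The minus sign is symmetric.
\end{proof}

\subsection{Proportionality}\label{ss.zeroone}

\begin{proposition}\label{p.prop}
We have~$c_-=c_+$.
\end{proposition}

\begin{proof}
We use the pair of Lemma~\ref{l.extremal}. For an open square~$V$, let~$\mathcal K_\pm(V)$ be the closure in~$C(\ol V)$ of the restrictions of those~$\psi\in\hat{\mathcal D}$ with~$\Pi_\pm(\psi)(V)=0$. By Lemma~\ref{l.forms}(iv) and the Cauchy--Schwarz inequality for~$\Pi_\pm$, it is an algebra containing the constants.

\step1 We show that~$\mathcal K_\pm(V)=C(\ol V)$ almost surely for every small square~$V$. Changing finitely many fields multiplies~$\Pi_\pm$ by a positive continuous function, and so leaves~$\mathcal K_\pm(V)$ unchanged. Apply Kolmogorov's zero--one law to its distances from a countable dense subset of~$C(\ol V)$. It follows that~$\mathcal K_\pm(V)$ almost surely equals a deterministic algebra. These deterministic algebras are compatible with restriction, and are covariant under translations and under the rotation~$\mathsf r$ by a right angle.

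By~\eqref{e.extremal}, there is a rational square~$B_{2r}(x)$ such that~$\mathcal K_\pm(B_{2r}(x))$ contains a function~$u$ which is not constant on~$B_r(x)$. The translates of~$u$ by vectors in~$B_r$ belong to~$\mathcal K_\pm(B_r(x))$, and hence so do their averages. This algebra therefore contains a nonconstant smooth function. After a translation, we obtain a smooth~$v$ with~$\nabla v(0)\neq0$ which belongs to~$\mathcal K_\pm(B_s)$ for small~$s$. So does~$v\circ\mathsf r$. The map~$(v,v\circ\mathsf r)$ is injective near the origin, and the Stone--Weierstrass theorem proves the claim.

\step2 Suppose that~$c_-<c_+$. Take~$f$ and~$u$ as in~\eqref{e.extremal} with the plus sign, and a small rational square~$V\subset O$ with~$\hat\Gamma(u)(V)>0$. If~$\Pi_-(\psi)(V)=0$, then the Cauchy--Schwarz inequality gives
\[
(c_+-c_-)\hat\Gamma(u,\psi)=\Pi_+(u,\psi)+\Pi_-(u,\psi)=0\qquad\text{on }V .
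\]
For~$\chi\in\hat{\mathcal D}\cap C_c(V)$, the product rule therefore yields
\[
0=\int e^fd\hat\Gamma(u,\chi\psi)=\int e^f\psi\,d\hat\Gamma(u,\chi).
\]
By Step~1, such~$\psi$ are dense in~$C(\ol V)$. Hence the measure~$\hat\Gamma(u,\chi)$ vanishes for every such~$\chi$. Applying this to both~$\chi$ and~$\chi u$ gives~$\chi\hat\Gamma(u)=0$, contradicting~$\hat\Gamma(u)(V)>0$.
\end{proof}

\subsection{The proportionality constant}

\begin{lemma}\label{l.one}
We have~$c_-\leq1\leq c_+$.
\end{lemma}

\begin{proof}
For~$|\theta|\leq1/2$, let~$m_N(\theta)$ be the~$e^{h_N}$-modulus of the horizontal crossings of~$Q_\theta:=[-1-\theta,1+\theta]\times[-1+\theta,1-\theta]$. Both~$m_N(\theta)$ and its reciprocal are bounded by capacities for~$e^{\pm h_N}$ of fixed polygonal condensers. Hence~$\log m_N(\theta)$ is uniformly bounded in~$L^2$. Its expectation is odd in~$\theta$, by~\eqref{e.dual}.

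Let~$\theta'>\theta$. Extend the minimizer for~$m_{N_i}(\theta)$ by~$0$ and~$1$ to the strip~$\{|x_2|<1-\theta\}$. The extensions are tame in small squares of the strip, hence locally precompact. After a cutoff away from~$Q_{\theta'}$, any subsequential limit~$\phi$ equals~$0$ and~$1$ on the vertical sides of~$Q_{\theta'}$, and~$\Gamma(\phi)(Q_{\theta'})\leq\liminf m_{N_i}(\theta)$ along that subsequence. A recovery sequence for~$\phi$ with respect to~$(a_i')$ then shows that, almost surely,
\[
\limsup_i\bigl(\log m_{M_i}(\theta')-\log m_{N_i}(\theta)\bigr)\leq\log c_+ .
\]
Take~$\theta'=\theta+\delta$, average over~$|\theta|\leq1/4$, and take expectations, using uniform integrability. By oddness,~$-C\delta\leq\log c_+$ for all small~$\delta>0$. Thus~$c_+\geq1$, and symmetrically~$c_-\leq1$.
\end{proof}

Hence~$c_-=c_+=1$, and all subsequential limits agree. By Proposition~\ref{p.tight}, the logarithm of each polygonal capacity converges in~$L^2$ along the full sequence.

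\subsection{Almost-sure convergence}

\begin{proposition}\label{p.as}
Almost surely, the sequence~$(e^{h_N})_{N\geq0}$ is convergent.
\end{proposition}

\begin{proof}
We return to the notation of Section~\ref{ss.tiles} and prove that
\begin{equation}\label{e.summable}
\P\bigl[\cp_{a'}(\mathcal C)>(1+C\ep)\cp_a(\mathcal C)\bigr]\leq C_\ep e^{-c_\ep\min\{N,M\}}.
\end{equation}
Letting either cutoff tend to infinity and applying the Borel--Cantelli lemma gives condition~(a). Condition~(b) then follows as at the beginning of Section~\ref{s.forms}.

\step1 We define a local event. Fix an integer~$J\geq KD/\ep$ and concentric rational square annuli~$\A_0\Subset\A_1\Subset\dots\Subset\A_{3J}\Subset\A$. Let~$\mathcal L(N,M)$ be the event that the following statements hold for all~$f\in\mathcal W$ and~$j<3J$, with~$b=e^{f+h_N}$ and~$b'=e^{f+h_M}$.
\begin{itemize}
\item We have~$\cp_{b'}(\ol\A_j,\A_{j+1})<1/\delta$.
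\item Every~$b$-harmonic~$v$ with~$\Gamma_b(v)(\A)\leq1$ is within~$\delta$, on~$\A_{3J}$, of a smooth~$v'$ satisfying~$\Gamma_{b'}(v')(\A_j)\leq\Gamma_b(v)(\A_{j+1})+\delta$.
\end{itemize}
For small~$\delta$, the first statement fails with probability at most~$p_0/2$. For fixed~$\delta$, the probability that the second fails tends to zero as~$N,M\to\infty$. Otherwise, in some environment, it would fail along two convergent sequences with the same limit. We could then extract limits of the functions~$f$ and~$v$, and take for~$v'$ a mollified recovery sequence, contradicting Lemma~\ref{l.forms}(i),(iii). Thus~$\P[\mathcal L(N,M)]\geq1-p_0$ for large~$N,M$.

\step2 We construct cheaper tiles. Let~$(z,r)$ be usable, with~$r=3^{-k}$. Suppose that~$f_{k,z}\in\mathcal W$, that~$\Theta_{k,z}\omega\in\mathcal L(N-k,M-k)$, and that~$B_{4r}(z)$ meets~$\{\ep\leq u\leq1-\ep\}$. Then~$u$ is harmonic in~$B_{4r}(z)$. With~$V_j:=z+r\A_j$, Lemma~\ref{l.good} gives
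\begin{equation}\label{e.core}
\nu(B_{27r}(z))\leq KD\,\nu(V_0).
\end{equation}
Hence some~$j\leq3J-3$ satisfies~$\nu(V_{j+3}\setminus V_j)\leq\ep\nu(V_0)$. Take~$V=V_{j+1}$ and~$V^+=V_{j+2}$. Rescale~$u$ to a function~$v$ of energy one on~$\A$; the case of constant~$u$ is trivial. In these variables, use~$\rho=|\nabla v'|+2\delta|\nabla\chi|$ on~$\ol\A_{j+2}$, where~$v'$ and the cutoff function~$\chi$ are given by Step~1 at index~$j+2$. For small~$\delta$, this tile has cost at most
\[
\nu(V_{j+3})+C\sqrt\delta\,\nu(B_{4r}(z))\leq(1+2\ep)\nu(V_j).
\]
We call~$V_j$ its \textbf{core}.

\step3 We cover in~$T$ generations. Let~$n_t:=4^t\lfloor4^{-T-2}\min\{N,M\}\rfloor$. By~\eqref{e.usable} and Lemma~\ref{l.scales}, outside an event of exponentially small probability, every relevant grid point of level~$n_t$ has an index~$k\in[n_t/2,n_t-1]$ at which Step~2 applies.

At generation~$t$, let~$S$ be the part of~$\{\ep\leq u\leq1-\ep\}$ not covered by the earlier sets~$V$. Choose such a radius at each grid point within~$3^{-n_t}/2$ of~$S$, and select disjoint squares~$B_{4r}(z)$ whose threefold enlargements cover~$S$. By~\eqref{e.core}, their cores have total mass at least~$\nu(S)/(KD)$. They miss the earlier cores, which are at distance at least~$c_\ep3^{-n_t/4}$ from~$S$.

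Let~$m_t$ be the mass outside all cores after generation~$t$. The set~$\{u<\ep\}\cup\{u>1-\ep\}$ has mass at most~$3\ep$, and the sets~$V$ exceed their cores by a total mass at most~$2\ep$. Hence
\[
m_t\leq m_{t-1}-\frac{m_{t-1}-5\ep}{KD},
\]
and~$m_T\leq6\ep$ for some~$T=T(\ep)$. Cover the rest of~$\ol U$ by~\eqref{e.crude} at level~$n_{T+1}$; the neighborhood appearing there misses all cores. The total cost is at most~$(1+2\ep)(1+\ep)+12K^2D\ep$, so~\eqref{e.tiles} gives~\eqref{e.summable}.
\end{proof}

The last ingredient is a percolation bound of the kind used in~\cite{DDDF,DW}.

\begin{lemma}\label{l.moments}
For all~$R,p\geq1$, we have~$\E[\sup_N\Lambda_R(e^{\pm h_N})^p]<\infty$.
\end{lemma}

\begin{proof}
By Proposition~\ref{p.as},~$\kappa_*:=\sup_N\kappa_N$ is finite. Call~$z\in3^{-k}\Z^2$ open if~$\kappa_*\circ\Theta_{k,z}\leq K'$. This percolation has a bounded range of dependence in lattice units. For large~$K'$, the Peierls argument shows that, outside an event of probability~$C9^ke^{-c3^k}$, every curve in~$\ol B_R$ of diameter at least~$1/R$ crosses~$B_{2\cdot3^{-k}}(z)\setminus\ol B_{3^{-k}}(z)$ for an open~$z$. By~\eqref{e.union},
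\[
\sup_N\Lambda_R(e^{\pm h_N})\leq C9^k\exp\Bigl(\sum_{j=0}^{k-1}\sup_{B_{R+1}}|g_j|\Bigr);
\]
for~$N<k$ this bound is immediate. Moreover,~$\P[\sup_{B_{R+1}}|g_j|>s]\leq C9^je^{-cs^2}$. Taking~$k=\lfloor t^{1/4}\rfloor$, we find that the logarithm of the left side exceeds~$t$ with probability at most~$Ce^{-ct^{3/2}}$.
\end{proof}

Theorem~\ref{t.B} follows from Proposition~\ref{p.as}, Lemmas~\ref{l.forms} and~\ref{l.moments}, and~\eqref{e.lower}.

\section{Convergence of the process}\label{s.process}

In this section we assume that~$\gamma<2$ and prove Theorem~\ref{t.A}(i).

\subsection{The reversible measure and the Green function}

Fix~$1<p_1<\min\{2,4/\gamma^2\}$. Then~$9^{1/p_1-1}e^{(p_1-1)\tau^2}<1$, so we can choose~$p\in(1,p_1)$ with
\[
\vartheta:=9^{1/p-1}e^{(p_1-1)\tau^2}<1 .
\]
We recall the chaos construction~\cite{Kah,RV}. The measures~$\mu_N^0:=e^{-H}\mu_N$ form a martingale. On a bounded square~$B$, its~$N$th increment is, given~$h_{N-1}$, a sum of~$C9^N$ centered and finitely dependent terms. The von Bahr--Esseen inequality bounds its~$L^{p_1}$ norm by~$C\vartheta^N$. Thus~$\sup_N\mu_N^0(B)\in L^{p_1}$, and~$\mu_N$ converges vaguely to a measure~$\mu$, almost surely. The event~$\{\mu(B)=0\}$ is a tail event of probability less than one, so~$\mu$ has full support.

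Let~$G_N^R$ be the Dirichlet Green function of~$-\nabla\cdot A_N\nabla$ in~$B_R$.

\begin{lemma}\label{l.L2}
For every~$R\geq1$,
\[
S_R:=\sup_N\sup_{x\in B_R}\int G_N^R(x,y)^2\mu_N(dy)\in L^p(\P),
\]
and~$\sup_N\sup_{x\in B_R}\mu_N(B_r(x))\to0$ almost surely as~$r\downarrow0$. The same holds with~$H$ replaced by a Lipschitz function~$f$ and an additional supremum over~$|f|\leq L+1$.
\end{lemma}

\begin{proof}
Fix~$m$ with~$3^m\geq2R$, and use~$\lambda_j$ from Lemma~\ref{l.green} with~$a=A_N$. Let~$n\geq0$ and~$-m\leq j\leq n$, and let~$x$ be within~$3^{-n}$ of a deterministic point~$z\in B_{R+1}$. Write~$\xi_l$ for the sum of the~$g_i(z)$ with~$0\leq i<\min\{l,N+1\}$, and~$n':=\min\{n,N+1\}$. By rescaling,
\begin{equation}\label{e.factor}
\lambda_j(x)\leq\Xi\,e^{-\xi_j},\qquad\mu_N(B_{3^{-n}}(x))\leq9^{-n}\,\Xi\,Y\,e^{\xi_n-n'\tau^2}.
\end{equation}
Here~$\Xi\geq1$ collects the supremum of~$e^{|H|}$, the oscillations of the coarser fields, and rescaled capacities. It does not depend on~$x$ or~$N$, and Lemma~\ref{l.moments} bounds each of its moments uniformly in~$j,n,z$. The variable~$Y:=1+\sup_M\mu_M^0(B_2)\circ\Theta_{n,z}$ lies in~$L^{p_1}$ and is independent of~$(\xi_j,\xi_n)$.

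The key observation is that~$\xi_n-2\xi_j$ has the law of~$\xi_n$. Consequently,
\[
\|e^{\xi_n-2\xi_j-n'\tau^2}\|_{p_1}=\|e^{\xi_n-n'\tau^2}\|_{p_1}\leq e^{(p_1-1)\tau^2n}.
\]
Apply H\"older's inequality to remove~$\Xi$, sum over the possible values of~$n'$, and take the maximum over~$C9^n$ points~$z$. This gives
\[
\Bigl\|\sup_N\sup_{x\in B_R}\mu_N(B_{3^{-n}}(x))\bigl(1+\lambda_j(x)^2\bigr)\Bigr\|_p\leq C(n+1)\vartheta^n ,
\]
which proves the assertion about small squares. By Lemma~\ref{l.green},
\[
\int_{B_1(x)}G_N^R(x,y)^2\mu_N(dy)\leq4\sum_{n\geq0}(n+m+1)\sum_{j=-m}^n\mu_N(B_{3^{-n}}(x))\lambda_j(x)^2,
\]
and the~$L^p$ norms of the suprema of these terms are summable. Outside~$B_1(x)$, Lemmas~\ref{l.green} and~\ref{l.moments} bound the Green function by a variable with all moments, and H\"older's inequality applies. Only the local supremum of~$|H|$ was used.
\end{proof}

\subsection{Tightness of the paths}

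Comparing generators shows that, for~$m\geq0$,
\begin{equation}\label{e.scaling}
(3^{-m}Z_{3^{\beta m}t})_{t\geq0}\ \text{ under }\mathbf P_x^N\ \text{ has law }\ \mathbf P^{N+m}_{3^{-m}x}\ \text{ in the environment }\Theta_{-m,0}\omega .
\end{equation}

\begin{lemma}\label{l.exit}
Almost surely, for all~$R,\delta,T>0$,
\[
\lim_{t\downarrow0}\sup_N\sup_{x\in B_R}\mathbf P_x^N[\sigma_\delta\leq t]=0,\qquad
\lim_{r\to\infty}\sup_N\sup_{x\in B_R}\mathbf P_x^N[\sigma_r\leq T]=0 .
\]
\end{lemma}

\begin{proof}
Consider the diffusions with coefficient~$e^{f+h_N}$ and reversible measure~$e^f\mu_N^0$, for all~$N$ and all Lipschitz~$f$ with~$|f|\leq L+1$. Let~$\mathcal G$ be the local event that all their mean exit times from~$\A_0$ are at most~$K_1$ from every starting point, and at least~$1/K_1$ from~$\partial B_2$. For large~$K_1$, we have~$\P[\mathcal G]\geq1-p_0$. The upper bound follows from Lemma~\ref{l.L2}. The lower bound follows from Lemmas~\ref{l.green} and~\ref{l.moments}, since~$\inf_N\inf_{y\in\partial B_2}\mu_N^0(B_{1/3}(y))>0$ almost surely. On~$\mathcal G$, the Markov property bounds the second moment of the exit time by~$2K_1^2$. By the Paley--Zygmund inequality, the exit time from a point of~$\partial B_2$ is at least~$1/(2K_1)$ with probability at least~$q:=1/(8K_1^4)$.

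Apply Lemma~\ref{l.scales} and the Borel--Cantelli lemma. Almost surely, for all large~$n$, each~$z\in3^{-n}\Z^2\cap B_{R+1}$ has at least~$n/3$ indices~$k\in[n/2,n]$ such that~$\Theta_{k,z}\omega\in\mathcal G$ and~$H+h_{k-1}$ stays within~$L+1$ of its value at~$z$ on~$B_{4\cdot3^{-k}}(z)$. For~$N\geq n$, the time unit in~$z+3^{-k}\A_0$ is~$3^{-\beta k}$. A path started within~$3^{-n}$ of~$z$ crosses all these disjoint annuli before time~$\sigma_\delta$. The strong Markov property gives
\[
\sup_{N\geq n}\sup_{x\in B_R}\mathbf P_x^N\bigl[\sigma_\delta<3^{-\beta n}/(2K_1)\bigr]\leq(1-q)^{n/3}.
\]
The finitely many diffusions with~$N<n$ have locally bounded drifts, so the first limit follows. By~\eqref{e.scaling}, the second supremum at~$r=3^m$ is stochastically dominated by the first at~$\delta=1$ and~$t=3^{-\beta m}T$. It therefore tends to zero in probability, and almost surely by monotonicity.
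\end{proof}

\subsection{Identification of the limit}

\begin{proof}[Proof of Theorem~\ref{t.A}(i)]
Fix an environment in which the preceding almost-sure statements hold. The sequence~$(A_N)$ is convergent by Lemma~\ref{l.forms}(vi); denote its limit form by~$\mathscr E^H$.

\step1 We show that the killed resolvents converge uniformly. Let~$\phi$ be continuous with~$|\phi|\leq1$, let~$\lambda>0$, and let~$v_N$ be the~$\lambda$-resolvent of~$\phi$ for the diffusion killed on leaving~$B_R$. Then~$v_N=\int G_N^R(\cdot,y)(\phi-\lambda v_N)(y)\,\mu_N(dy)$, with~$|\phi-\lambda v_N|\leq2$.

For~$0\leq\psi\leq1$, the function~$\int G_N^R(\cdot,y)\psi(y)\,\mu_N(dy)$ is uniformly bounded. It differs from its harmonic replacement in~$B_r(x)\cap B_R$ by at most~$(S_R\,\mu_N(B_r(x)))^{1/2}$, which is uniformly small for small~$r$. This replacement, extended by zero outside~$B_R$, is tame in~$B_r(x)$. Hence~$(v_N)$ is equicontinuous on~$\ol B_R$.

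Among functions vanishing outside~$B_R$, the function~$v_N$ minimizes~$\mathcal E_{A_N}(v)+\int(\lambda v^2-2\phi v)\,d\mu_N$. By Lemma~\ref{l.forms}(i),(ii), every uniform limit minimizes~$\mathscr E^H(v)+\int(\lambda v^2-2\phi v)\,d\mu$ in the same class. This functional is strictly convex, so~$v_N$ converges.

\step2 We pass to path laws. By Lemma~\ref{l.exit}, the resolvents without killing converge locally uniformly on bounded continuous functions. The same holds along uniformly bounded sequences of continuous functions that converge locally uniformly. By the Markov property, the expectation of
\[
\int_{(0,\infty)^l}e^{-\sum_j\lambda_js_j}\prod_{j=1}^l\phi_j(Z_{s_1+\dots+s_j})\,ds,\qquad\phi_j\in C_b(\R^2),\ \lambda_j>0,
\]
is an iterated resolvent, so it converges locally uniformly in the starting point. These bounded continuous functionals determine a law on continuous paths.

If~$x_N\to x$, then~$(\mathbf P^N_{x_N})$ is tight, by Lemma~\ref{l.exit}, the strong Markov property and Aldous's criterion. It therefore converges to a law~$\mathbf P_x$ on~$C([0,\infty),\R^2)$ depending only on~$x$. This gives locally uniform convergence and the continuity of~$x\mapsto\mathbf P_x$. The Markov property passes to the limit. Continuity of the paths and of~$x\mapsto\mathbf P_x$ gives the strong Markov property, by approximating stopping times from above.
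\end{proof}

\section{The limiting process and the transition}\label{s.limit}

In this section we prove the remaining assertions of Theorem~\ref{t.A}.

\begin{proof}[Proof of Theorem~\ref{t.A}(ii)]
Symmetry with respect to~$\mu_N$, tested on compactly supported continuous functions, passes to the limit by~(i). For fixed~$x$, the second bound in~\eqref{e.factor} shows that~$9^n\mu(B_{3^{-n}}(x))\to0$ in probability, since~$h_{n-1}(x)-n\tau^2\to-\infty$. By Lebesgue's differentiation theorem and Fubini's theorem, the absolutely continuous part of~$\mu$ vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.A}(iii)]
The drifts are stationary, so the annealed law of~$Z-Z_0$ does not depend on~$x$. By~\eqref{e.scaling} and~(i), it is invariant under~$Z\mapsto3^{-1}Z_{3^\beta\cdot}$. We have~$\mathbf E^N_0[\sigma_1]\leq(S_1\mu_N(B_1))^{1/2}$. Since~$\sigma_1$ is positive and lower semicontinuous, it follows that~$0<\E[\mathbf E_0[\sigma_1]]<\infty$. Scaling and monotonicity in~$r$ give the two-sided bound.

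Under the annealed law, the sequence~$U_k:=\log(3^{\beta k}\sigma_{3^{-k}})$,~$k\in\Z$, is stationary, and~$U_{k+1}-U_k\leq\beta\log3$. Birkhoff's theorem, applied to these increments, shows that~$U_k/k$ has an almost-sure limit in~$[-\infty,\infty)$ as~$k\to\pm\infty$. By stationarity,~$U_k/k\to0$ in probability, so both limits are zero. Thus~$\sigma_r=r^{\beta+o(1)}$ as~$r\downarrow0$ and as~$r\to\infty$. Inverting this relation proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.A}(iv)]
Let~$P_t$ be the semigroup at cutoff~$N$ killed on leaving~$B_R$, with generator~$\mathcal L$. Then~$P_t\phi$ is the Green potential of~$-\mathcal LP_t\phi$, and the spectral theorem gives~$\|\mathcal LP_t\|\leq1/t$ on~$L^2(\mu_N)$. Hence
\[
P_t\phi(x)\leq S_R^{1/2}\,t^{-1}\|\phi\|_{L^2(\mu_N)}\qquad\text{for all }x\in B_R,\ t>0,\ 0\leq\phi\in C_c(B_R).
\]
The paths staying in~$B_R$ up to time~$t$ form an open set, so this bound passes to the limit. Letting~$R\to\infty$ proves absolute continuity with respect to~$\mu$.

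By~(ii), the transition laws are singular with respect to nondegenerate Gaussian laws. For degenerate ones, it suffices to show that~$\mu$ charges no line. It has no atoms by Lemma~\ref{l.L2}. On triples of points at mutual distance larger than~$\delta$, the measures~$\E[(\mu_N^0)^{\otimes3}]$ have densities bounded uniformly in~$N$. Hence, almost surely,~$\mu^{\otimes3}$ gives no mass to collinear triples of distinct points, and every line is~$\mu$-null.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.A} for~$\gamma\geq2$]
The covariance of~$h_N$ differs by a bounded amount from~$\gamma^2\log^+\bigl(1/(|x-y|\vee3^{-N})\bigr)$. For such covariances and~$\gamma\geq2$, Kahane's degeneracy theorem and comparison inequality~\cite{Kah,RV} give~$\mu_N(B)\to0$ in probability for every bounded~$B$. By Lemma~\ref{l.green},
\[
\mathbf E_x^N[\sigma_{3^m}]\leq2\sum_{n\geq-m}\sum_{j=-m}^n\mu_N(B_{3^{-n}}(x))\,\lambda_j(x).
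\]
Each term tends to zero in probability, by Lemma~\ref{l.moments}. For fixed~$N$ and~$n\geq0$, the bounds~\eqref{e.factor} hold without the supremum in the definition of~$Y$, and then~$\E Y\leq C$. Also~$\E e^{\xi_n-\xi_j-n'\tau^2}\leq1$. By the Cauchy--Schwarz inequality, the square root of each term has expectation at most~$C3^{-n}$, uniformly in~$N$. The sum therefore tends to zero in probability, which rules out tightness of the annealed laws along any subsequence.
\end{proof}

\end{document}
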